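\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\newcommand{\MM}{\mathfrak M}
\newcommand{\cc}{\mathbf c}
\newcommand{\fr}{\mathrm{fr}}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{A mirror theorem for moduli spaces of vector bundles on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
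We construct a Laurent polynomial mirror for the moduli space of stable bundles of any rank, with fixed determinant of coprime degree, on a curve of any genus $g\ge 2$, and prove that it computes the quantum period. This extends the rank two theorem of Belmans, Galkin and Mukhopadhyay to all ranks. The mirror is glued along a trivalent graph from copies of one vertex potential. We also show that the resulting integrals satisfy equations of the periodic quantum Toda lattice.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Rietsch \cite{Rie}, generalizing Givental \cite{Giv2}, proved that integrals of the form $\int e^{\mathcal F}\omega$ solve the quantum Toda lattice. By Kim's theorem \cite{Kim}, these are the quantum differential equations of a full flag variety. One of her integration cycles is a compact torus, over which the integral is a constant term. In this form a mirror theorem can be asked for any Fano manifold $\mathcal N$. The \emph{quantum period} of $\mathcal N$ is the generating series of genus zero Gromov--Witten invariants
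\[
G_{\mathcal N}(t)=1+\sum_{\beta\ne0}
\langle \tau_{\delta(\beta)-2}(\mathrm{pt})\rangle_{0,1,\beta}\;t^{\delta(\beta)},
\qquad \delta(\beta)=-K_{\mathcal N}\cdot\beta .
\]
One looks for a Laurent polynomial $W$ in $\dim\mathcal N$ variables such that $G_{\mathcal N}(t)$ is the constant term of $e^{tW}$, see \cite{CCGGK}.

For flag varieties the mirror conjecture has since been proved at the level of $D$-modules \cite{LT,Chow}. In this paper we pass from reductive groups to loop groups. Let $\mathcal N$ be the moduli space of stable bundles of rank $n$, with fixed determinant of degree $d$ prime to $n$, on a curve of genus $g\ge2$. For every connected trivalent graph $\Gamma$ of genus $g$ we define a Laurent polynomial $W_{\Gamma,d}$ in $\dim\mathcal N=(n^2-1)(g-1)$ variables, with nonnegative integer coefficients. Our main result, Theorem~\ref{t:main}, is that
\begin{equation}\label{e:main}
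G_{\mathcal N}(t)=\CT\, e^{\,tW_{\Gamma,d}}
\end{equation}
for all $n$, $d$, $g$ and $\Gamma$.

\subsection{}
The polynomial $W_{\Gamma,d}$ is a sum, over the vertices of $\Gamma$, of copies of a \emph{vertex potential} that depends only on $n$. The vertex potential has four terms for $n=2$ and twelve terms for $n=3$. In general its monomials lie in an explicit finite set, and each coefficient counts solutions of an explicit system of polynomial equations. We do not give a closed formula for these coefficients when $n\ge4$. We also make no claim about the part of the quantum $D$-module that is not seen by the quantum period.

\subsection{}
In rank two, graph potentials were introduced by Belmans, Galkin and Mukhopadhyay \cite{BGM1}, who proved \eqref{e:main} in \cite{BGM2} using toric degenerations and holomorphic discs. The shape of $W_{\Gamma,d}$ is taken from their work. Kontsevich and Odesskii \cite{KO} found the rank two vertex potential as a multiplication kernel. We know of no earlier mirror partner for $\mathcal N$ in any rank $n\ge3$. As explained in \cite{BGM2}, already the rank two spaces lie outside the usual scope of the methods that apply to homogeneous spaces, toric varieties and their complete intersections.

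\subsection{}
Our proof uses no toric degeneration of $\mathcal N$. It has three steps.

In Section~\ref{s:vol} we write $G_{\mathcal N}$ as a sum of equivariant volumes of spaces of framed sheaves on the product of the curve with $\PP^1$. This follows the point of view of Givental \cite{Giv1} and Braverman \cite{Br}. The spaces are quasimap spaces in the sense of Nesterov \cite{Nes}.

In Section~\ref{s:glue} we prove a gluing formula that reduces everything to parabolic bundles on a line with three marked points. It combines localization with a universality argument modelled on \cite{EGL}.

In Sections~\ref{s:chart} and~\ref{s:count} we treat the three-pointed line. The main geometric observation is that its moduli stack has a log Calabi--Yau torus chart, given by flag minors taken in a zigzag order. The volumes then count solutions of Bethe-type equations, and this count factorizes. The coordinates are those of Fock and Goncharov \cite{FG}, and the charts are modelled on \cite{GHK}. The idea of computing periods by naive curve counts comes from \cite{KY,Man}, although we use none of their results.

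\subsection{}
Section~\ref{s:toda} returns to the Toda lattice. We show that the integral of the vertex potential intertwines three copies of the Hamiltonian of \cite{Rie}, with the affine simple root added. As a result, $G_{\mathcal N}$ is the trace of an operator commuting with the periodic Toda Hamiltonian. The appearance of this Hamiltonian agrees with its role in gauge theory \cite{Br,NS}.

\section{Notation and Preliminaries}

We work over $\C$ and fix $n\ge2$. Let $\Lambda=\Z^{\Z/n}/\Z(1,\dots,1)$ be the weight lattice of $SL_n$, with generators $\epsilon_a$ and the usual inner product. The affine simple roots are $\alpha_a=\epsilon_{a-1}-\epsilon_a$ for $a\in\Z/n$. For $\theta\in\Lambda$ put $(\theta^*)_a=\theta_{-a}$ and $(\sigma\theta)_a=\theta_{a-1}$, and write $q^\theta$ for the corresponding monomial. The constant term is denoted by $\CT$.

Let $u$ be the coordinate on $\PP^1$. For a tuple $v=(v_\nu)$ of nonnegative integers, $\A^v$ is the space of tuples of monic polynomials in $u$ of degrees $v_\nu$. The group $\C^*$ rescales $u$, with weights $1,\dots,k$ on the space of monic polynomials of degree $k$. Equivariant integrals are defined by localization, with the parameter of $\C^*$ set to $1$. For an invariant cycle $Z$ in $\A^v$ we put $\vol Z=\int_Z1$. If $Z$ is equivariantly finite of degree $D$ over $\A^{v'}$, then
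\begin{equation}\label{e:degree}
\vol Z=D\Big/\prod_\nu v'_\nu!\,.
\end{equation}

\subsection{Orbicurves}\label{s:orbi}
An \emph{orbicurve} $\CC$ is the $n$-th root stack of a smooth projective curve $C$ along finitely many marked points. At a marked point $p$ there is a divisor $\tilde p$ with $n\tilde p=p$. We label the characters of its stabilizer by $\Z/n$, so that $\OO(\tilde p)$ has character $1$. A rank $n$ bundle is \emph{regular} if every character occurs in its fibre at every marked point. Equivalently, it is a parabolic bundle on $C$ with full flags.

We write $\MM$ for the component of the stack of coherent sheaves on $\CC$ that contains the regular bundles of a given degree. It is smooth and irreducible, with affine diagonal. The sheaves whose torsion subsheaf has class $\tau$ form a substack of codimension
\begin{equation}\label{e:torsion}
\ell(\tau)+\chi(\tau,\tau)\ \ge\ 2 .
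\end{equation}
Here $\ell(\tau)=-\chi(\tau,E)$ for $E$ regular. So the simple sheaf $S_{p,a}$ at $\tilde p$ with character $a$ has $\ell=1$, and an ordinary point has $\ell=n$. The form $\chi(\tau,\tau)$ is nonnegative, and equals $1$ on $S_{p,a}$.

The part with character $a$ of the derived restriction of the universal sheaf to $\tilde p$ is a perfect complex $\mathcal L_{p,a}$ of rank one on $\MM$. For $f:\PP^1\to\MM$ we define $\theta_p(f)\in\Lambda$ by $\theta_p(f)_a=\deg f^*\mathcal L_{p,a}$.

\subsection{Based maps}
A \emph{based map} to a stack $\mathfrak X$ is a map $f:\PP^1\to\mathfrak X$ together with an identification of $f(\infty)$ with a given base point. The following is the usual theory of free curves, compare \cite[II.3]{Kol}. We apply it to $\MM$ and to quotients of smooth varieties by tori.

\begin{lem}\label{l:free}
Let $\mathfrak X$ be smooth and irreducible, and let the base point be very general. Then all based maps are unobstructed. Under evaluation at $u=0$, the preimage of a given reduced closed substack of codimension $k$ is reduced of codimension $k$. A general based map in any component avoids a given closed substack of codimension at least two, and is transversal to a given reduced divisor.
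\end{lem}

\begin{proof}
Let $\mathcal T$ be the zeroth cohomology sheaf of the pullback by $f$ of the tangent complex. The obstruction space is $H^1(\mathcal T(-1))$. The stack of all maps has countably many components. By generic smoothness, $H^0(\mathcal T)\to\mathcal T|_\infty$ is therefore onto whenever $f(\infty)$ is very general. Hence $H^1(\mathcal T(-1))=0$.

This vanishing also shows that, on the stack of all maps, evaluation at $0$ is smooth at $f$. The preimage of our substack is thus reduced of codimension $k$, and it remains so in a very general fibre of evaluation at $\infty$. The last assertion follows because translations of $u$ act on based maps.
\end{proof}

\begin{lem}\label{l:extend}
Let $R$ be a discrete valuation ring and $V\subset\PP^1_R$ an open subset. Let $j:V^\circ\hookrightarrow V$ be the complement of finitely many closed points of the special fibre. A map $V^\circ\to\MM$ that sends the generic point of the special fibre to a vector bundle extends uniquely to $V$.
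\end{lem}

\begin{proof}
The corresponding sheaf $\EE$ on $\CC\times V^\circ$ is torsion free, and the missing locus has codimension two. So $j_*\EE$ is coherent and flat over $R$. For a uniformizer $\varpi$, the sheaf $j_*\EE/\varpi$ embeds in $j_*(\EE/\varpi)$ and is therefore torsion free. By the fibrewise criterion, $j_*\EE$ is flat over $V$. Any flat extension has depth at least two along the missing locus, so it equals $j_*\EE$.
\end{proof}

\section{The vertex potential}\label{s:vertex}

\subsection{}
List the numbers $1,\dots,n$ in the zigzag order $1,3,5,\dots,6,4,2$, and call the entries $\zeta(1),\dots,\zeta(n)$, with indices read in $\Z/n$. We call the pairs $e_a=\{\zeta(a),\zeta(a+1)\}$ \emph{links}. Two links are \emph{short}, namely $e_n=\{1,2\}$ and $\{n-1,n\}$. (For $n=2$ they are still regarded as distinct.) The other links are \emph{long}, and have the form $\{i-1,i+1\}$ with $1<i<n$.

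Let $J$ be the disjoint union of the set of links and the set of intervals $[i,j]\ne[1,n]$ with $1\le i\le j\le n$. The short links and the intervals containing $1$ or $n$ are called \emph{frozen}. There are $2n$ of these. The other elements of $J$ are \emph{mutable}. For $v\in\Z_{\ge0}^J$, let $|v|$ be the sum of all entries and $|v|_{\fr}$ the sum of the frozen entries.

Take variables $x_\nu$ for $\nu\in J$. For an interval $I$ put
\[
\Delta_I=x_I\prod_{e\cap I\ne\emptyset}x_e^{-1},
\]
where the product is over links, and put $\Delta_\emptyset=1$. For $1<i\le j<n$ define
\begin{equation}\label{e:X}
X_{ij}=\frac{\Delta_{[i-1,j-1]}\,\Delta_{[i,j+1]}\,\Delta_{[i+1,j]}}
{\Delta_{[i+1,j+1]}\,\Delta_{[i-1,j]}\,\Delta_{[i,j-1]}} .
\end{equation}
For mutable $\nu$ we write $X_\nu=X_{ij}$ if $\nu=[i,j]$, and $X_\nu=X_{ii}$ if $\nu$ is the link $\{i-1,i+1\}$. We use the same convention for any family indexed by the pairs $(i,j)$. Note that $X_\nu$ does not involve $x_\nu$.

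Let $b_{ij}(v)$ be the degree of $X_{ij}$ when $x_\nu$ is given degree $v_\nu$. The map $b:\Z^J\to\Z^{\binom{n-1}2}$ is onto, because \eqref{e:X} can be solved for $x_{[i-1,j]}$ successively.

\subsection{}
Let $\phi=(\phi_{ij})$ be a family of rational functions of $u$.

\begin{defn}
A point $x\in\A^v$ is a \emph{solution for $\phi$} if the following hold. The product $\prod_\nu x_\nu$ has only simple roots, every $\phi_{ij}$ is finite and nonzero at these roots, and for every mutable $\nu$,
\begin{equation}\label{e:bethe}
\phi_\nu(u)\,X_\nu(x(u))=-1\qquad\text{at each root $u$ of }x_\nu .
\end{equation}
\end{defn}

Suppose $|v|_{\fr}=1$. Let $\Phi_v$ be the space of families $\phi$ of polynomials of degree less than $2|v|$. Let $\mathcal B_v\subset\A^v\times\Phi_v\times\C$ be the closure of the set of triples $(x,\phi,\kappa)$ such that $x$ is a solution for $\kappa\phi$. For fixed $x$ and $\kappa\ne0$, the equations \eqref{e:bethe} are independent affine linear conditions on $\phi$. Hence $\mathcal B_v$ is irreducible of dimension $\dim\Phi_v+2$, and it is smooth at the solutions. Consider the smooth variety
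\[
\mathcal D_v=\{\,x_\nu=(u-u_0)^{v_\nu}\text{ for all }\nu,\ \ u_0\in\C\,\}\times\Phi_v\times\{0\}.
\]

\begin{defn}
Let $\mathsf N_v\ge0$ be the multiplicity of $\mathcal D_v$ in the divisor $\kappa=0$ on $\mathcal B_v$. The \emph{vertex potential} is
\[
W=\sum_{|v|_{\fr}=1}\mathsf N_v\,z^v .
\]
\end{defn}

In other words, take a general $\phi$ and put the frozen root at $0$. Then $\mathsf N_v$ counts the solutions for $\kappa\phi$ whose roots all tend to $0$ as $\kappa\to0$.

We show in Lemma~\ref{l:limit} that $\mathsf N_v=0$ unless, for all $1<i\le j<n$,
\begin{equation}\label{e:ineq}
v_{[i,j]}+\delta_{ij}\,v_{\{i-1,i+1\}}\ \le\ v_{[i+1,j+1]}+v_{[i-1,j]}+\delta_{i2}\,v_{e_n}.
\end{equation}
These inequalities bound the mutable entries by a linear function of the frozen ones, by induction on decreasing $j$ and then increasing $i$. So $W$ is a polynomial.

\section{The mirror to $\mathcal N$}\label{s:mirror}

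\subsection{}
Abbreviate $v_{[i,i]}$ to $v_i$. With the convention $v_{[1,n]}=0$, put $f_0=0$ and
\[
f_c=\sum_{i\le c}v_i-\sum_{e\subset[1,c]}v_e-v_{[1,c]}\qquad(1\le c\le n).
\]
Define three linear maps $\theta_1,\theta_2,\theta_3:\Z^J\to\Lambda$ by
\begin{equation}\label{e:theta}
\theta_1(v)_a=v_{\zeta(a)}-v_{e_{a-1}},\qquad
\theta_2(v)_{-a}=v_{\zeta(a)}-v_{e_a},\qquad
\theta_3(v)_{-c}=f_c-f_{c-1}.
\end{equation}
The substitution
\[
z^v\mapsto q_1^{\theta_1(v)}q_2^{\theta_2(v)}q_3^{\theta_3(v)}s^{b(v)}
\]
turns $W$ into a Laurent polynomial $W(q_1,q_2,q_3;s)$, where $s$ consists of $\binom{n-1}2$ variables.

\subsection{}\label{s:graph}
Let $\Gamma$ be a connected trivalent graph with $2g-2$ vertices, with loops and multiple edges allowed. Orient its edges, and number the three half-edges at each vertex in any way. Each vertex receives a copy of $W$ with its own variables $s$, and each edge receives $n-1$ variables $q$. At the head of an edge we replace $q_i^\theta$ by $q^\theta$, and at the tail by $q^{-\theta^*}$. At one chosen half-edge we first replace $\theta$ by $\sigma^k\theta$, where
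\[
k=d-(n-1)(g-1).
\]

\begin{defn}
The \emph{graph potential} $W_{\Gamma,d}$ is the sum of these $2g-2$ copies of $W$.
\end{defn}

The number of variables is $(3g-3)(n-1)+(2g-2)\binom{n-1}2=(n^2-1)(g-1)$.

\subsection{}\label{s:examples}
For $n=2$ all elements of $J$ are frozen. Writing $q_i$ for $q_i^{\epsilon_1}$ we get
\[
W=\frac{q_1q_2}{q_3}+\frac{q_1q_3}{q_2}+\frac{q_2q_3}{q_1}+\frac1{q_1q_2q_3},
\]
which is a vertex potential of \cite{BGM1}.

For $n=3$ the long link is $e_1$, and
\[
X_{22}=\frac{x_{[1,1]}\,x_{[2,3]}\,x_{e_2}}{x_{[3,3]}\,x_{[1,2]}\,x_{e_3}} .
\]
By \eqref{e:ineq} there is at most one mutable root, and it can occur only if the frozen root belongs to the denominator. The equation $\kappa\phi(u)=-u$ has one small root. Hence
\[
W=z_{[1,1]}+z_{[2,3]}+z_{e_2}+(z_{[3,3]}+z_{[1,2]}+z_{e_3})(1+z_{[2,2]}+z_{e_1}).
\]

\section{Statement of the main theorem}

Let $C$ be a smooth projective curve of genus $g\ge2$, and let $d$ be prime to $n$. The moduli space $\mathcal N$ of stable bundles of rank $n$ on $C$ with a fixed determinant of degree $d$ is a Fano manifold of index two, and it carries a universal bundle \cite{Ram}.

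\begin{thm}\label{t:main}
For every connected trivalent graph $\Gamma$ of genus $g$ we have
\[
G_{\mathcal N}(t)=\CT\,e^{\,tW_{\Gamma,d}}
=\frac1{(2\pi i)^{\dim\mathcal N}}\int_{(S^1)^{\dim\mathcal N}}e^{\,tW_{\Gamma,d}}\ \omega ,
\]
where $\omega$ is the standard invariant volume form on the torus.
\end{thm}

In particular the regularized quantum period of $\mathcal N$ equals $\sum_k\CT(W_{\Gamma,d}^k)\,t^k$. It is therefore a period of the pencil of hypersurfaces $tW_{\Gamma,d}=1$, and satisfies a Picard--Fuchs equation.

For example, let $n=3$ and $g=2$, and take the graph with a triple edge. Section~\ref{s:examples} then gives $G_{\mathcal N}=1+9t^4+48t^6+\cdots$. These two coefficients can be checked directly from \eqref{e:volc} below. For $d=2$, the first counts the $3^2$ maximal line subbundles of a general bundle, and the second comes from Hecke modifications at one point.

\section{A chart for bundles on the three-pointed line}\label{s:chart}

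\subsection{}
Let $\MM_2$ be the stack $\MM$ for $\PP^1$ with marked points $0,\infty$, in degree zero. By the Birkhoff decomposition, its vector bundles are indexed by the affine Weyl group, with codimension equal to length. Put $L=\OO(\tilde0-\tilde\infty)$. The open stratum consists of the bundle
\[
E_0=\bigoplus_{a\in\Z/n}L^a ,
\]
whose automorphism group is a torus $T$ of rank $n$.

There are $n$ strata of codimension one, whose closures we call $D_{e_a}$. On $D_{e_a}$ the summand $L^a\oplus L^{a+1}$ is replaced by $R^+\oplus R^-$, where
\[
R^+=L^a(\tilde0)=L^{a+1}(\tilde\infty),\qquad R^-=R^+(-\tilde0-\tilde\infty).
\]
A transversal slice is the line $\Ext^1(R^+,R^-)$. The automorphism group is a torus extended by the line $\Hom(R^-,R^+)$. By \eqref{e:torsion} we can ignore all other sheaves when computing with line bundles.

On these strata $\ell_a=\Hom(L^a,E)$ is a line bundle. Consider the evaluation map $\bigoplus L^a\otimes\ell_a\to E$. Along $D_{e_a}$, both $L^a$ and $L^{a+1}$ map into $R^+$, vanishing at $\tilde0$ and at $\tilde\infty$ respectively. The determinant is linear in the extension class, so it vanishes to first order. It follows that
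\begin{equation}\label{e:eigen}
\mathcal L_{0,a}=\ell_a(D_{e_a}),\qquad \mathcal L_{\infty,-a}=\ell_a(D_{e_{a-1}})
\end{equation}
outside codimension two.

\subsection{}
Let $\MM_3$ be the stack $\MM$ for $\PP^1$ with marked points $0,\infty,1$, in degree $(n-1)/2$. A bundle in $\MM_3$ is a bundle $E$ in $\MM_2$ together with a full flag $F_\bullet$ in the fibre $E|_1$. Here $\mathcal L_{1,-c}=F_c/F_{c-1}$. Scalars act on $\det\mathcal L_{1,-1}$ with weight one, so $\MM_3=\MM_3'\times B\C^*$ for a stack $\MM_3'$.

Over the open stratum we have $E|_1=\bigoplus\ell_a$. We give the summand $\ell_a$ the label $\zeta(a)$. For $I\subset[1,n]$ the flag then has a Pl\"ucker coordinate
\[
\Delta_I:\det F_{|I|}\to\bigotimes_{\zeta(a)\in I}\ell_a .
\]
Near $D_{e_a}$, with slice parameter $\varepsilon$, the lines $\ell_a$ and $\ell_{a+1}$ are spanned by $r^+$ and $r^++\varepsilon r^-$ for suitable vectors $r^\pm$. So $\Delta_I$ has a simple pole along $D_e$ if $e$ meets $I$, and has neither a zero nor a pole there otherwise.

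Let $D_I$ be the closure of $\{\Delta_I=0\}$, and let $x_\nu$ be the canonical section of $\OO(D_\nu)$. This agrees with the notation of Section~\ref{s:vertex}, and each $X_{ij}$ is a rational function on $\MM_3$. The interval minors are coordinates on the torus where none of them vanishes \cite{BFZ}. Solving \eqref{e:X} successively, we see that the $X_{ij}$ identify the complement of $\bigcup_{\nu\in J}D_\nu$ in $\MM_3'$ with $(\C^*)^{\binom{n-1}2}$.

\begin{lem}\label{l:classes}
We have $-K_{\MM_2}\sim2\sum_eD_e$ and $-K_{\MM_3}\sim\sum_{\nu\ \mathrm{frozen}}D_\nu$. If $f:\PP^1\to\MM_3$ has $\deg f^*D_\nu=v_\nu$, then its invariants $\theta_p(f)$ at $p=0,\infty,1$ are $\theta_1(v),\theta_2(v),\theta_3(v)$.
\end{lem}

\begin{proof}
The canonical bundle of $BT$ is trivial, so $-K_{\MM_2}$ is a combination of the $D_e$. At a general point of $D_e$, consider the automorphism that rescales $R^-$. It has weight $1$ on $\OO(D_e)$, and weight $\chi(R^-,E)-\chi(E,R^-)=2$ on $-K_{\MM_2}$. This gives the first formula.

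In additive notation, and with $D_{[1,n]}=0$,
\begin{equation}\label{e:DI}
D_I\sim-\det F_{|I|}+\sum_{\zeta(a)\in I}\ell_a+\sum_{e\cap I\ne\emptyset}D_e .
\end{equation}
The relative anticanonical class of the flag bundle is $\sum_{c=1}^{n-1}(\det E|_1-2\det F_c)$. By \eqref{e:DI}, the sum $\sum_{c=1}^{n-1}(D_{[1,c]}+D_{[c+1,n]})$ exceeds it by one copy of $D_e$ for each short link and two copies for each long link. This gives the second formula.

Finally, normalize $\deg f^*F_1=0$. Then \eqref{e:DI} gives $\deg f^*\ell_a=v_{\zeta(a)}-v_{e_{a-1}}-v_{e_a}$ and $\deg f^*F_c=f_c$. Now use \eqref{e:eigen}.
\end{proof}

\subsection{}
Put $B_{ij}=\Delta_{\{i-1\}\cup[i+1,j+1]}$. The three-term Pl\"ucker relation reads
\[
\Delta_{[i,j]}B_{ij}=\Delta_{[i+1,j+1]}\Delta_{[i-1,j]}+\Delta_{[i,j+1]}B_{i,j-1}.
\]
Define polynomials $P_{ij}(X)$ by $P_{i,i-1}=1$ and $P_{ij}=1+X_{ij}P_{i,j-1}$. By induction on $j$, we get $B_{ij}=P_{ij}\,\Delta_{[i+1,j+1]}\Delta_{[i-1,j]}/\Delta_{[i,j]}$. Clearing the poles of $B_{ij}$ along the $D_e$ gives a regular section
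\begin{equation}\label{e:B}
\widetilde B_{ij}=
\frac{x_{[i+1,j+1]}\,x_{[i-1,j]}\,x_{e_n}^{\delta_{i2}}}
{x_{[i,j]}\,x_{\{i-1,i+1\}}^{\delta_{ij}}}\;P_{ij}(X).
\end{equation}
Hence $P_{ij}$ vanishes on $D_{[i,j]}$, and $P_{ii}=1+X_{ii}$ vanishes on the divisor of the link $\{i-1,i+1\}$. For $j>i$, the function $X_{i,j-1}$ vanishes on $D_{[i,j]}$, while $X_{ij}$ and $P_{i,j-2}$ are regular there. We conclude that
\begin{equation}\label{e:minus1}
X_\nu=-1\quad\text{on }D_\nu\text{, for every mutable }\nu .
\end{equation}

We now glue one chart for each $\nu\in J$ along the torus $(\C^*)^J$. In the chart of $\nu$, all $x_\mu$ with $\mu\ne\nu$ are invertible. If $\nu$ is frozen, $x_\nu$ ranges over $\C$. If $\nu$ is mutable, the chart is $\{x_\nu x_\nu'=1+X_\nu\}$. The result is a smooth variety $Y$ with disjoint prime divisors $\{x_\nu=0\}$. The subtorus $H\subset(\C^*)^J$ on which all $X_{ij}$ equal $1$ acts on $Y$.

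\begin{prop}\label{p:chart}
The stacks $\MM_3'$ and $[Y/H]$ are isomorphic outside closed substacks of codimension at least two, with $D_\nu$ corresponding to $\{x_\nu=0\}$. In particular each $\widetilde B_{ij}$ is regular on $Y$.
\end{prop}

\begin{proof}
The line bundles $\OO(D_\nu)$, with the relations among them given by the $X_{ij}$, define an $H$-torsor $\widetilde\MM$ over $\MM_3'$. On it the $x_\nu$ are functions, and they identify an open part of $\widetilde\MM$ with $(\C^*)^J$.

A general point of $D_\nu$ in $\widetilde\MM$ has no automorphisms. Indeed, by \eqref{e:DI} such an automorphism acts trivially on all $\ell_a\otimes\ell_{a'}^{-1}$ and all $\OO(D_e)$. Up to a scalar it is therefore trivial, or else $\nu$ is a link and it comes from $\Hom(R^-,R^+)$. But a nonzero element of this space moves a general flag.

By \eqref{e:minus1}, the birational map $\widetilde\MM\dashrightarrow Y$ is defined at the general point of every $D_\nu$. The form $\Omega=\bigwedge d\log x_\nu$ on $Y$ has simple poles along the frozen divisors, and no other zeros or poles. So on $\widetilde\MM$ the divisor
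\[
\operatorname{div}\Omega+\sum_{\nu\ \mathrm{frozen}}D_\nu
\]
is effective. It descends to $\MM_3$, where it is linearly trivial by Lemma~\ref{l:classes}. The stack $\MM_3$ has no nonconstant functions, since an open part of it is the quotient of the flag variety by $T$. Hence this divisor is zero.

It follows that the map is \'etale at the general point of every $D_\nu$. It is birational and bijective on prime divisors, which proves the proposition.
\end{proof}

\section{Volumes of spaces of based maps}\label{s:vol}

\subsection{}
Let $E$ be a regular bundle on an orbicurve $\CC$. A based map to $\MM$ with base point $E$ is the same as a torsion free sheaf $\EE$ on $\CC\times\PP^1$ that is identified with $E$ along $\CC\times\infty$. We do not distinguish between sheaves that differ by a power of $\OO_{\PP^1}(1)$. Let $\mathcal M(E)$ be the resulting stack. Its tangent complex is $\mathbb T=R\Hom(\EE,\EE(-\infty))[1]$, and we denote the rank of $\mathbb T$ by $\delta$. Thus $\delta=-\deg f^*K_\MM$.

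The $\C^*$-equivariant sheaves are given near $u=0$ by $\bigoplus_kE_ku^k$, where
\[
0\subset\dots\subset E_k\subset E_{k+1}\subset\dots\subset E
\]
is a finite filtration by subsheaves, taken up to a shift of the index. Writing $\gr_k=E_k/E_{k-1}$, we have in $K$-theory
\begin{equation}\label{e:T}
\mathbb T=-\sum_{k,l}R\Hom(\gr_k,\gr_l)\otimes R\Gamma\bigl(\PP^1,\OO((k-l)\cdot0-\infty)\bigr).
\end{equation}
Taking ranks gives $\delta=\sum_k\langle E_k\rangle$, where by Riemann--Roch
\begin{equation}\label{e:slope}
\langle E'\rangle:=\chi(E',E/E')-\chi(E/E',E')=2(\operatorname{rk}E'\deg E-n\deg E').
\end{equation}

Let $\cc$ record the numerical classes of the $E_k$. It determines $\delta$ and the $\theta_p$. It also determines the splitting type $\mu\in\Lambda/S_n$ of $\EE$ along a general $\PP^1$.

The filtrations of class $\cc$ form a projective scheme $\Fl_\cc(E)$. Since $\Ext^2$ vanishes on $\CC$, the stack of all filtered bundles is smooth, and $\Fl_\cc(E)$ is a fibre of its map to the smooth stack of bundles. So $\Fl_\cc(E)$ has a virtual class. Its virtual tangent space is the $\C^*$-fixed part $\sum_{k<l}R\Hom(\gr_k,\gr_l)$ of \eqref{e:T}. The number
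\begin{equation}\label{e:volc}
\vol_\cc=\int_{[\Fl_\cc(E)]^{\mathrm{vir}}}\frac1{e(\mathbb T^{\mathrm{mov}})}
\end{equation}
is deformation invariant, so it does not depend on the regular bundle $E\in\MM$. We put
\[
Z(\MM)=\sum_\cc\vol_\cc\;t^\delta\prod_pq_p^{\theta_p},
\]
and we write $Z^\mu(\MM)$ for the part of this sum of splitting type $\mu$.

\subsection{}
We need three stacks: $\MM_2$, $\MM_3$, and the stack $\MM_C$ of sheaves of rank $n$ and degree $d$ on the unmarked curve $C$. Each contains an open substack $\mathfrak U\cong U\times B(\C^*)^r$ with $U$ affine, and carries sections $x_\nu$ of line bundles, with two properties:
\begin{itemize}
\item $\mathfrak U$ is the locus where no $x_\nu$ vanishes;
\item Laurent monomials in the $x_\nu$ generate $\C[U]$.
\end{itemize}
For $\MM_2$ and $\MM_3$ we use the sections from Section~\ref{s:chart}. For $\MM_C$ we use a basis of sections of a very ample line bundle on the moduli space of stable bundles. These extend to $\MM_C$ because the unstable locus has codimension at least two. In each case the inclusion of $\mathfrak U$ is affine, so its complement is purely of codimension one. This gives the first property.

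For $E\in\mathfrak U$, the divisors of the sections $f^*x_\nu$ define an equivariant map
\[
\rho:\mathcal M(E)\to\bigsqcup_v\A^v .
\]

\begin{prop}\label{p:proper}
In these three cases let $E$ be very general. The part $\mathcal M$ of $\mathcal M(E)$ with given $\delta$ and $(\theta_p)$ is a smooth algebraic space of finite type and of dimension $\delta$, and $\rho$ is proper on it. The corresponding coefficient of $Z(\MM)$ is $\vol\rho_*[\mathcal M]$. For $\MM_C$ and $\MM_3$, all nonempty $\Fl_\cc(E)$ have $\delta\ge0$, and there are finitely many for each $\delta$.
\end{prop}

\begin{proof}
The algebra $\operatorname{End}E$ is $\C$ or $\C^n$. An endomorphism of $\EE$ has constant eigenvalues, so it is zero if it vanishes at $\infty$. Hence there are no automorphisms, and smoothness follows from Lemma~\ref{l:free}.

Next we check the valuative criterion. Let $R$ be a discrete valuation ring with fraction field $K$. Let $f$ be a based map over $K$ whose monic polynomials $x_\nu$ have coefficients in $R$. Let $V\subset\PP^1_R$ be the complement of their zeros. It contains the section $\infty$. The map $V_K\to U$ extends uniquely to $V$, by the second property above. The $(\C^*)^r$-torsor on $V_K$ has a unique extension to $V$ compatible with its trivialization at $\infty$. So $f$ extends uniquely to $V\cup\PP^1_K$, and then to $\PP^1_R$ by Lemma~\ref{l:extend}.

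We now bound the fixed locus, following an argument of Schofield \cite{Sch}. Suppose $\operatorname{End}E=\C$ and $0\ne E'\subsetneq E$. Generic smoothness of the relative Quot scheme shows that the surjection $\Ext^1(E,E)\to\Ext^1(E',E/E')$ is zero. So $\Ext^1(E',E/E')=0$. Moreover $\Hom(E/E',E')=0$ and $\Ext^1(E/E',E')\ne0$, because $E$ is simple. Hence $\langle E'\rangle\ge1$. A filtration therefore has at most $\delta$ proper nonzero terms, and by \eqref{e:slope} these have finitely many possible classes.

For $E=E_0$ we have $\langle E'\rangle\ge0$, with equality only for sums of some of the $L^a$. The terms with $\langle E'\rangle>0$ are bounded as before. The remaining terms are nested, so their number is bounded in terms of $\delta$ and $\theta_0$.

Thus the fixed locus of $\mathcal M$ is of finite type. By the valuative criterion, every point of $\mathcal M$ flows to a fixed point. So $\mathcal M$ is swept out by a neighbourhood of finite type of the fixed locus, and is itself of finite type. The formula for the coefficient is the localization theorem.
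\end{proof}

\begin{cor}\label{c:period}
We have $Z(\MM_C)=G_{\mathcal N}$.
\end{cor}

\begin{proof}
Let $E$ be very general, and take $\det E$ as the fixed determinant. A based map to the stable locus has constant determinant, so it is a based map to $\mathcal N$. By Lemma~\ref{l:free} these maps are dense in $\mathcal M$, and $\rho$ is injective on them. So $\rho_*[\mathcal M]$ is the closure of the space of based maps to $\mathcal N$ of anticanonical degree $\delta$.

Now consider stable maps to $\mathcal N\times\PP^1$ of degree $(\beta,1)$ that have no bubble over $\infty$ and send $\infty$ to $E$. Their moduli space is also proper over $\A^v$. By localization, the integral of $1$ over its virtual class is $\langle\tau_{\delta-2}(\mathrm{pt})\rangle_{0,1,\beta}$. For both facts see \cite{Giv1}.

Suppose bubbles are attached at $k\ge1$ points. Since $\mathcal N$ has index two, the main component has degree at most $\delta-2k$, and it is unobstructed. So the image of this locus in $\A^v$ has dimension at most $\delta-k$. Hence the virtual class also pushes forward to $\rho_*[\mathcal M]$.
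\end{proof}

\begin{cor}\label{c:cylinder}
We have $Z(\MM_2)=\sum_{\theta\in\Lambda}q_0^\theta q_\infty^{\theta^*}$. This remains true when the integrals \eqref{e:volc} for $E_0$ are taken $T$-equivariantly.
\end{cor}

\begin{proof}
By Lemma~\ref{l:classes}, the maps of degree $v$ form a space of dimension $2|v|$. It is proper over $\A^v$, which has dimension $|v|$. So the equivariant pushforward vanishes unless $v=0$. For $v=0$ we have based maps to $BT$, and there is one for each $\theta$.
\end{proof}

\section{A gluing formula}\label{s:glue}

\subsection{}
We compute \eqref{e:volc} at a split regular bundle $E=\bigoplus_{i=1}^nL_i$. The torus $T=(\C^*)^n$ acts, with equivariant parameters $\lambda=(\lambda_i)$. A fixed filtration is a direct sum of filtrations of the $L_i$. The $i$-th of these is $0$ for $k<-m_i$ and $L_i(-D_{i,k})$ for $k\ge-m_i$, where the effective divisors $D_{i,k}$ decrease to zero. Write
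\[
D_{i,k}-D_{i,k+1}=Q_{i,k}+\sum_pr_{i,k,p}\,\tilde p,\qquad 0\le r_{i,k,p}<n,
\]
with $Q_{i,k}$ an effective divisor on $C$. The fixed components are then products of symmetric powers of $C$, and they are unobstructed. By virtual localization \cite{GP}, each contributes the integral of the inverse Euler class of the $T\times\C^*$-moving part of \eqref{e:T}.

For $m\in\Lambda$, let $Z^m(\CC,L_\bullet)$ be the sum of the contributions with this $m$, weighted by $t^\delta\prod q_p^{\theta_p}$. The same definition makes sense for disconnected $\CC$. The series has three properties.
\begin{enumerate}
\item By \eqref{e:slope}, $\delta$ exceeds its value at $D_{i,k}=0$ by $2n\sum\deg D_{i,k}$. So $Z^m$ is a Laurent series in $t$ whose coefficients are Laurent polynomials in the $q_p$ over $\mathbb Q(\lambda)$. Its leading coefficient is a nonzero monomial.
\item Moving $\theta_p$ from its leading value by a sum of $j$ roots, with $j$ minimal, raises $\delta$ by at least $2j$.
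\item The sum $\sum_{m\in\mu}Z^m$ is regular at $\lambda=0$, with value $Z^\mu(\MM)$. This is because each $\Fl_\cc(E)$ is projective.
\end{enumerate}

\begin{lem}\label{l:universal}
The series $Z^m(\CC,L_\bullet)$ is multiplicative under disjoint union. It depends only on $\chi(\OO_C)$, on the degrees of the $L_i$, and on the list of characters of the $L_i$ at the marked points.
\end{lem}

\begin{proof}
For a disjoint union, the fixed components are products and $\mathbb T$ is a direct sum. This gives multiplicativity.

Let $L_i'$ be the pushforward of $L_i$ to $C$. Pull back each fixed component to a power of $C$. By \eqref{e:T}, the class $\mathbb T$ is a combination, with equivariant weights, of terms
\[
R\Gamma\Bigl(C,\ L_j'\otimes L_i'^{-1}\bigl(Q+\textstyle\sum_pk_p\,p\bigr)\Bigr).
\]
Here $Q$ is an integer combination of the universal divisors, and the integers $k_p$ depend only on the characters and on the $r_{i,k,p}$.

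By Grothendieck--Riemann--Roch, the integrand is a universal expression in the listed invariants, the diagonal classes, and the classes $K_C$, $c_1(L'_i)$ and $[p]$ on the factors. The integral of a monomial in these classes is either zero or, up to sign, a product of numbers $\deg K_C$, $\deg L_i'$ and $\deg[p]=1$. These depend only on the listed invariants.
\end{proof}

\begin{prop}\label{p:glue}
Attach a copy of $Z(\MM_3)$ to each vertex of $\Gamma$, and make the substitutions of Section~\ref{s:graph}. The constant term of the product is $Z(\MM_C)$.
\end{prop}

\begin{proof}
Call a marked point a \emph{head} if $L_i$ has character $i$ there for all $i$, and a \emph{tail} if $L_i$ has character $-i$. By Lemma~\ref{l:universal}, forgetting a head divides $Z^m$ by a series that depends only on $m$ and on the variable $q$ at that point. The same holds for a tail. Up to scalar factors in $\mathbb Q(\lambda)((t))$, write these two series as
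\[
\psi_m=\sum_\theta A_{m\theta}\,q^\theta=q^m+O(t),\qquad
\psi_m'=\sum_\theta A'_{m\theta}\,q^{\theta^*}=q^{m^*}+O(t).
\]

Let $\mathcal F$ be the two-pointed line with $L_i=L^i$. It has one head and one tail, so $Z^m(\mathcal F)=\gamma_m\psi_m(q_0)\psi'_m(q_\infty)$ for a scalar $\gamma_m=1+O(t)$. Corollary~\ref{c:cylinder} says that
\[
A^{\mathsf t}\,\gamma\,A'=1,\qquad \gamma=\operatorname{diag}(\gamma_m).
\]
By property (2), $A$ and $A'$ are band matrices modulo every power of $t$. Such matrices form a $t$-adically complete ring. The matrices $A$, $A'$ and $\gamma$ are invertible in this ring, since they are congruent to $1$ modulo $t$. Therefore $AA'^{\mathsf t}=\gamma^{-1}$, that is,
\begin{equation}\label{e:orth}
\sum_\theta A_{m\theta}A'_{m'\theta}=\delta_{mm'}\,\gamma_m^{-1}.
\end{equation}

For each vertex $w$ of $\Gamma$, take a three-pointed line $\mathcal P_w$ with a split regular bundle whose heads and tails match the orientation of $\Gamma$. Choose all these bundles of degree $(n-1)/2$, except at the distinguished vertex, where we take degree $(n-1)/2+k$. At that vertex, tensoring with $\OO(k\tilde p)$ identifies the stack with $\MM_3$ and replaces $\theta_p$ by $\sigma^k\theta_p$.

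The characters cancel along every edge, so $d_i=\sum_w\deg L_i^{(w)}$ is an integer. We have $\sum_id_i=(n-1)(g-1)+k=d$. Choose line bundles of degrees $d_i$ on $C$. Then $\bigsqcup_w\mathcal P_w$ has the same invariants as the union of $C$ with $3g-3$ copies of $\mathcal F$. By Lemma~\ref{l:universal} and \eqref{e:orth},
\[
\CT\prod_wZ^{m_w}(\mathcal P_w)=
\begin{cases}Z^m(C)&\text{if all $m_w$ are equal to $m$,}\\0&\text{otherwise.}\end{cases}
\]
Now sum each $m_w$ over an orbit $\mu_w$ and set $\lambda=0$, using property (3). Then sum over the $\mu_w$. The last sum is finite in each degree in $t$, by Proposition~\ref{p:proper}.
\end{proof}

\section{Counting maps to the three-pointed stack}\label{s:count}

\begin{lem}\label{l:limit}
Suppose $x^{(k)}$ is a solution for $\kappa_k\phi^{(k)}$, where $\kappa_k\to0$ and $x^{(k)}\to x$. Suppose that near $u_0$ the $\phi^{(k)}$ converge uniformly to holomorphic functions without zeros. Then the orders of vanishing of the $x_\nu$ at $u_0$ satisfy \eqref{e:ineq}. In particular, if no frozen $x_\nu$ vanishes at $u_0$, then no $x_\nu$ does.
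\end{lem}

\begin{proof}
Since $b$ is onto, there are Laurent monomials $\eta_\nu$ in the functions $\kappa_k\phi^{(k)}_{ij}$ such that $X(\eta)=\kappa_k\phi^{(k)}$. By \eqref{e:bethe}, the functions $\eta_\nu x_\nu^{(k)}$ map a small disc around $u_0$ holomorphically to $Y$. So $\widetilde B_{ij}$ is holomorphic along this map, by Proposition~\ref{p:chart}.

Let $M_{ij}$ be the monomial factor in \eqref{e:B}. Dividing by the unit $M_{ij}(\eta)$, we find that
\[
M_{ij}(x^{(k)})\,P_{ij}\bigl(\kappa_k\phi^{(k)}X(x^{(k)})\bigr)
\]
is holomorphic on the disc. On a small circle around $u_0$ it converges uniformly to $M_{ij}(x)$. Hence $M_{ij}(x)$ has no pole at $u_0$, which is \eqref{e:ineq}.
\end{proof}

\begin{prop}\label{p:pants}
We have $Z(\MM_3)=\CT_s\,e^{\,tW(q_1,q_2,q_3;s)}$, where $\CT_s$ is the constant term in the variables $s$.
\end{prop}

\begin{proof}
Let $\mathcal M_v\subset\mathcal M(E)$ be the space of maps with $\deg f^*D_\nu=v_\nu$. It is empty unless $b(v)=0$, which we now assume. By Lemma~\ref{l:classes} it has dimension $|v|_{\fr}$, and it suffices to show that
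\begin{equation}\label{e:goal}
\vol\rho_*[\mathcal M_v]=\text{the coefficient of $z^v$ in }e^W .
\end{equation}

\smallskip
\noindent(1) \emph{The volume counts solutions.}
Let the base point $E$ have coordinates $X=\kappa\xi$, with $\xi\in(\C^*)^{\binom{n-1}2}$. A based map to $[Y/H]$ that is transversal to the divisors is the same as a solution for the constant family $\kappa\xi$. Apply Lemma~\ref{l:free} to both $\MM_3$ and $[Y/H]$, and use Proposition~\ref{p:chart}. For very general $\kappa\xi$, the scheme of solutions and the space $\mathcal M_v$ are then both smooth, and $\rho$ identifies dense open subsets of them.

Let $\A^{\fr}$ be the space of frozen polynomials. Consider the closure of the set of triples $(x,\xi,\kappa)$ for which $x$ is a solution for $\kappa\xi$. It is stable under rescaling $u$. By Lemma~\ref{l:limit}, its fibre over $\kappa=0$ and the origin of $\A^{\fr}$ contains no $x$ other than the origin of $\A^v$. All weights are positive, so for fixed $\xi$ and small $\kappa$ the closure is finite over the space of frozen polynomials and values of $\kappa$.

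Fix very general $\xi$ and very general frozen polynomials. For all but countably many small $\kappa$ we then have:
\begin{itemize}
\item[$(*)$] every point of $\mathcal M_v$ with these frozen polynomials is a solution, and the solutions form a finite reduced scheme.
\end{itemize}
If $D$ is the number of solutions, then \eqref{e:degree} gives $\vol\rho_*[\mathcal M_v]=D/\prod_{\nu\ \mathrm{frozen}}v_\nu!$.

\smallskip
\noindent(2) \emph{The solutions split into clusters.}
Let $u_r$ run over the frozen roots. By finiteness and Lemma~\ref{l:limit}, for small $\kappa$ every root of every solution lies close to some $u_r$. So $x=\prod_rx^r$ with $x^r\in\A^{v^r}$. Here $\sum_r v^r=v$, and the frozen part of $v^r$ consists of the single root $u_r$. Fix such a decomposition $(v^r)$.

\smallskip
\noindent\emph{Claim: the number of solutions with this decomposition is $\prod_r\mathsf N_{v^r}$.}
\smallskip

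Put $\Psi^r(x)=\xi\prod_{r'\ne r}X(x^{r'})$. These functions of $u$ have no zeros or poles near $u_r$. Let $\bar\Psi^r(x)\in\Phi_{v^r}$ be their remainders modulo $(\prod_\nu x^r_\nu)^2$, which depend holomorphically on $x$. Then $x$ is a solution for $\kappa\xi$ if and only if each $x^r$ is a solution for $\kappa\bar\Psi^r(x)$.

Let $\mathcal B$ be the fibre product of the $\mathcal B_{v^r}$ over the $\kappa$-line. We work near the point where $\kappa=0$, all roots of $x^r$ equal $u_r$, and $\phi^r=\bar\Psi^r(x)$. By Lemma~\ref{l:limit}, the divisor $\kappa=0$ on $\mathcal B$ is there the cycle $\prod_r\mathsf N_{v^r}\cdot\prod_r\mathcal D_{v^r}$. Impose the equations
\begin{equation}\label{e:couple}
\phi^r=\bar\Psi^r(x),\qquad\text{the frozen root of $x^r$ is }u_r .
\end{equation}
They cut $\prod_r\mathcal D_{v^r}$ transversally in one point. By conservation of number, for small $\kappa\ne0$ they cut out $\prod_r\mathsf N_{v^r}$ nearby points of $\mathcal B$, counted with multiplicity.

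It remains to show that each such point $x$ is a solution, and not only a limit of solutions for the individual clusters. Its multiplicity is then one by $(*)$, because near a solution $\mathcal B_{v^r}$ is defined by the equations \eqref{e:bethe}.

\smallskip
\noindent(3) \emph{Each point comes from $\mathcal M_v$.}
A solution $(x^r,\phi^r,\kappa)$ defines a map to $[Y/H]$ on the locus where $\phi^r$ has no zeros, with $X=\kappa\phi^rX(x^r)$. The values and first derivatives of $\phi^r$ at the roots can be prescribed freely, subject to \eqref{e:bethe}. So for a general point of $\mathcal B_{v^r}$, this map meets the divisors of $Y$ at general points. By Proposition~\ref{p:chart} it is then a map to $\MM_3$.

Choose an arc $\operatorname{Spec}R\to\mathcal B_{v^r}$ whose generic point is of this kind and whose special point is the given one. Add to $\phi^r$ the product of $(\prod_\nu x_\nu^r)^2$ with a family of rational functions of $u$ regular near $u_r$, chosen so that the special value of $\phi^r$ becomes $\Psi^r(x)$. This changes neither values nor first derivatives at the roots. We obtain a map to $\MM_3$ on an open subset of $\A^1_R$ containing the roots, with the finitely many roots in the special fibre removed. By Lemma~\ref{l:extend} it extends over these points. The pullback of $D_\nu$ is the divisor of $x_\nu^r$, because this holds outside codimension two.

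Now restrict to the special fibre, and do this for every $r$. The map to $\mathfrak U$ given by $X=\kappa\xi X(x)$ then extends to a based map $f\in\mathcal M_v$ with $\rho(f)=x$. By $(*)$, $x$ is a solution. This proves the Claim.

\smallskip
Finally, write $W=\sum_{\nu\ \mathrm{frozen}}W_\nu$, where $W_\nu$ collects the terms divisible by $z_\nu$. Summing the Claim over all decompositions shows that $D$ is the coefficient of $z^v$ in $\prod_\nu W_\nu^{v_\nu}$. Dividing by $\prod_{\nu\ \mathrm{frozen}}v_\nu!$ gives \eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Corollary~\ref{c:period} and Proposition~\ref{p:glue}, $G_{\mathcal N}$ is the constant term in the edge variables of a product of copies of $Z(\MM_3)$, one for each vertex. By Proposition~\ref{p:pants}, each factor is the constant term of $e^{tW}$ in its own variables $s$. Hence $G_{\mathcal N}=\CT\,e^{\,tW_{\Gamma,d}}$.
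\end{proof}

\section{The periodic quantum Toda lattice}\label{s:toda}

Define the Laplace operator by $\Delta q^\theta=\langle\theta,\theta\rangle q^\theta$, and put
\[
\mathcal H=\frac12\Delta-t^2\sum_{a\in\Z/n}q^{\alpha_a}.
\]
For $t=1/z$ this is the Hamiltonian of \cite{Rie} for $SL_n$, with the affine simple root added. We write $\mathcal H_i$ for this operator acting in the variables $q_i$.

\begin{prop}\label{p:toda}
The integral $S=\CT_s\,e^{\,tW(q_1,q_2,q_3;s)}$ satisfies
\[
\mathcal H_1S=\mathcal H_2S=\mathcal H_3S .
\]
\end{prop}

\begin{proof}
We have $S=Z(\MM_3)$ by Proposition~\ref{p:pants}. Let $\mathcal M$ be as in Proposition~\ref{p:proper}, and let $\mathrm{ev}:\mathcal M\to\MM_3$ be evaluation at $u=0$. The class $\sum_a\operatorname{ch}_2(\mathcal L_{p,a})$ is $\operatorname{ch}_2$ of the universal sheaf at one point of the orbicurve, so it does not depend on $p$. We integrate its pullback over $\mathcal M$.

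The determinant of $f^*\mathcal L_{p,a}$ has degree $\theta_{p,a}$ and is trivialized at $\infty$. So $\mathrm{ev}^*c_1(\mathcal L_{p,a})$ is the constant $\theta_{p,a}$, up to a sign independent of $a$. Here we fix a twist by $\OO_{\PP^1}(1)$, and then $\sum_a\theta_{p,a}$ does not depend on $p$.

Let $\Sigma_a$ be the closure of the locus of sheaves with torsion subsheaf $S_{p,a}$. By \eqref{e:torsion} it has codimension two, and all other sheaves with torsion at $p$ lie in codimension at least three. At a general point of $\Sigma_a$, the torsion free quotient $E'$ has a two-dimensional eigenspace of character $a-1$. This eigenspace is the normal slice $\Ext^1(S_{p,a},E')$. On the slice, $\mathcal L_{p,a-1}$ is the tautological complex $\OO\to\OO^2$, and the other $\mathcal L_{p,a'}$ are line bundles. Hence $c_2(\mathcal L_{p,a-1})=[\Sigma_a]$. By Lemma~\ref{l:free}, $\mathrm{ev}^{-1}(\Sigma_a)$ is reduced of codimension two.

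Let $\EE\in\mathrm{ev}^{-1}(\Sigma_a)$, and let $\EE'$ be obtained by replacing $\EE$ with its double dual along $u=0$. Put $\ell=\ell(\EE'/\EE)$. Then $\delta(\EE')=\delta-2\ell$, and $\rho(\EE)$ differs from $\rho(\EE')$ by powers of $u$. So components with $\ell\ge2$ are contracted by $\rho$ and contribute nothing.

For $\ell=1$, the sheaf $\EE$ is the kernel of the unique surjection from $\EE'$ to $S_{p,a}$ placed at $u=0$. Then $\theta_p(\EE)=\theta_p(\EE')+\alpha_a$, and the other $\theta_{p'}$ are unchanged. Any $\EE'$ that is locally free along $u=0$ can occur.

Since $\operatorname{ch}_2=\frac12c_1^2-c_2$, our integral is the coefficient of $t^\delta\prod q_p^{\theta_p}$ in $\mathcal H_pS$, up to a term that does not depend on $p$.
\end{proof}

Consider the graph with two vertices joined by a double edge, and with one free leg at each vertex. Glue two copies of $S$ along the double edge, and write the result as $\sum S_{\theta\theta'}\,q^\theta q'^{\theta'}$. Define an operator by $\mathcal Q\,q^\eta=\sum_\theta S_{\theta\eta^*}\,q^\theta$.

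\begin{cor}
The operator $\mathcal Q$ commutes with $\mathcal H$, and
\[
G_{\mathcal N}=\operatorname{Tr}\bigl(\sigma^{\,d-(n-1)(g-1)}\,\mathcal Q^{\,g-1}\bigr).
\]
\end{cor}

\begin{proof}
The map $\theta\mapsto-\theta^*$ permutes the $\alpha_a$, and $\mathcal H$ is symmetric for the pairing $\CT(fg)$. So $\mathcal H$ can be moved along edges. By Proposition~\ref{p:toda} it can also be moved through vertices. This proves the first assertion. The second is Theorem~\ref{t:main} for the necklace made of $g-1$ such graphs.
\end{proof}

For $n=2$ the operator $\mathcal H$ is the Mathieu operator, and the trace formula is the kind used in \cite{BGM1} to compute periods of graph potentials.

\begin{thebibliography}{99}

\bibitem{BGM1} P.~Belmans, S.~Galkin and S.~Mukhopadhyay, \emph{Graph potentials and topological quantum field theories}, arXiv:2205.07244.

\bibitem{BGM2} P.~Belmans, S.~Galkin and S.~Mukhopadhyay, \emph{Graph potentials and symplectic geometry of moduli spaces of vector bundles}, arXiv:2206.11584.

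\bibitem{BFZ} A.~Berenstein, S.~Fomin and A.~Zelevinsky, \emph{Parametrizations of canonical bases and totally positive matrices}, Adv. Math. \textbf{122} (1996).

\bibitem{Br} A.~Braverman, \emph{Instanton counting via affine Lie algebras I: equivariant $J$-functions of (affine) flag manifolds and Whittaker vectors}, CRM Proc. Lecture Notes \textbf{38} (2004).

\bibitem{Chow} C.~H.~Chow, \emph{The $D_\hbar$-module mirror conjecture for flag varieties}, arXiv:2311.15523.

\bibitem{CCGGK} T.~Coates, A.~Corti, S.~Galkin, V.~Golyshev and A.~Kasprzyk, \emph{Mirror symmetry and Fano manifolds}, European Congress of Mathematics (Krak\'ow 2012), EMS, 2013.

\bibitem{EGL} G.~Ellingsrud, L.~G\"ottsche and M.~Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. \textbf{10} (2001).

\bibitem{FG} V.~Fock and A.~Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES \textbf{103} (2006).

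\bibitem{Giv1} A.~Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices (1996), no.~13.

\bibitem{Giv2} A.~Givental, \emph{Stationary phase integrals, quantum Toda lattices, flag manifolds and the mirror conjecture}, Amer. Math. Soc. Transl. Ser.~2 \textbf{180} (1997).

\bibitem{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. \textbf{135} (1999).

\bibitem{GHK} M.~Gross, P.~Hacking and S.~Keel, \emph{Birational geometry of cluster algebras}, Algebr. Geom. \textbf{2} (2015).

\bibitem{KY} S.~Keel and T.~Y.~Yu, \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. \textbf{198} (2023).

\bibitem{Kim} B.~Kim, \emph{Quantum cohomology of flag manifolds $G/B$ and quantum Toda lattices}, Ann. of Math. \textbf{149} (1999).

\bibitem{Kol} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

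\bibitem{KO} M.~Kontsevich and A.~Odesskii, \emph{Multiplication kernels}, Lett. Math. Phys. \textbf{111} (2021).

\bibitem{LT} T.~Lam and N.~Templier, \emph{The mirror conjecture for minuscule flag varieties}, Duke Math. J. \textbf{173} (2024).

\bibitem{Man} T.~Mandel, \emph{Fano mirror periods from the Frobenius structure conjecture}, preprint, 2019.

\bibitem{NS} N.~Nekrasov and S.~Shatashvili, \emph{Quantization of integrable systems and four dimensional gauge theories}, arXiv:0908.4052.

\bibitem{Nes} D.~Nesterov, \emph{Quasimaps to moduli spaces of sheaves}, arXiv:2111.11417.

\bibitem{Ram} S.~Ramanan, \emph{The moduli spaces of vector bundles over an algebraic curve}, Math. Ann. \textbf{200} (1973).

\bibitem{Rie} K.~Rietsch, \emph{A mirror symmetric solution to the quantum Toda lattice}, Comm. Math. Phys. \textbf{309} (2012), arXiv:0705.3202.

\bibitem{Sch} A.~Schofield, \emph{General representations of quivers}, Proc. London Math. Soc. \textbf{65} (1992).

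\end{thebibliography}

\end{document}
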